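\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=30truemm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\WP}{\omega_{\mathrm{WP}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Weil--Petersson volumes and bounded sections of CM line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Weil--Petersson form of constant scalar curvature K\"ahler manifolds has finite volume in every polarized algebraic family. When the automorphism groups are finite, this volume equals the growth rate of the spaces of bounded sections of the CM line bundle. As an application, the Fujiki--Schumacher moduli spaces have finite volume.
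\end{abstract}
\maketitle

\section{Introduction}

\subsection{Weil--Petersson volumes}
Fujiki--Schumacher \cite{FS} constructed moduli spaces of polarized manifolds with constant scalar curvature K\"ahler (cscK) metrics, and Dervan--Naumann \cite{DN} extended the construction to arbitrary automorphism groups. These spaces carry a Weil--Petersson form, which is the curvature of a metric on the CM line bundle. The volume of a compact subspace is therefore an intersection number.

The moduli spaces themselves are rarely compact, and two questions arise. Is the Weil--Petersson volume finite? Does it still count sections of the CM line bundle? Finiteness is known for locally symmetric moduli spaces, where Mumford \cite{Mum} also answered the second question. It is known for Calabi--Yau manifolds by Lu--Sun \cite{LS}, for canonically polarized manifolds by Song--Sturm--Wang \cite{SSW}, and for K\"ahler--Einstein Fano manifolds by Li--Wang--Xu \cite{LWX}. These results rest on Hodge theory or on a good compactification of the moduli space. Neither tool is available for a general polarization, and to our knowledge both questions were open in that case.

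\subsection{Main results}
Throughout, $\pi\colon(X,L)\to S$ is a \emph{smooth polarized family}. This means that $S$ is a smooth quasi-projective variety of dimension $m$, that $\pi$ is smooth and projective with connected fibers of dimension $n\ge1$, and that $L$ is a $\pi$-ample line bundle. Let $\lambda$ be its CM line bundle. Minimizing the Mabuchi functional on each fiber gives a possibly singular metric $e^{-\Phi}$ on $\lambda$ (Definition \ref{de-cm}).

Let $U\subset S$ be the largest Euclidean open set over which the fibers have cscK metrics that can locally be chosen to vary smoothly. Then $\WP=dd^c\Phi$ on $U$. Our first result needs no assumption on automorphisms.

\begin{thm}\label{thm-finite}
We have $\int_U\WP^m<\infty$.

Moreover, let $(\overline X,\overline L)\to\overline S$ be a flat polarized extension of $\pi$ with reduced fibers, where $\overline S$ is smooth and projective and $\overline X$ is normal and $\mathbb Q$-Gorenstein. Then its CM line bundle $\overline\lambda$ satisfies $\int_U\WP^m\le\mathrm{vol}(\overline\lambda)$.
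\end{thm}

Our second result computes the volume. For sufficiently divisible $l$, let $H^0_{\mathrm b}(S,l\lambda)$ be the space of algebraic sections $f$ of $l\lambda$ with $\log|f|^2\le l\Phi+O(1)$ on $S$.

\begin{thm}\label{thm-main}
Suppose that some fiber has a cscK metric and finite $\mathrm{Aut}(X_s,L_s)$. Then
\[
\int_U\WP^m=\lim_{l\to\infty}\frac{m!}{l^m}\dim H^0_{\mathrm b}(S,l\lambda).
\]
\end{thm}

We deduce this from the following description of $\Phi$ near infinity. It says that $\Phi$ is a limit of algebraic metrics in the boundary topology of Yuan--Zhang \cite{YZ}.

\begin{thm}\label{thm-approx}
Under the assumption of Theorem \ref{thm-main}, $U$ contains a dense affine Zariski open set $S^\circ$ on which $\lambda$ is trivial and which has the following property. Fix a closed embedding $S^\circ\subset\mathbb C^r$. For every $\epsilon>0$ there are $l>0$ and regular functions $f_1,\dots,f_j$ on $S^\circ$ such that
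\[
\Bigl|\Phi(s)-\frac1l\log\sum_i|f_i(s)|^2\Bigr|\le\epsilon\log(1+|s|^2)+O(1)\qquad\text{on }S^\circ.
\]
\end{thm}

\subsection{Outline of the proof}
The set $U$ is a priori open only in the Euclidean topology, so we must control $\Phi$ across its boundary. The first ingredient is the following.

\begin{prop}\label{prop-psh}
The weight $\Phi$ is plurisubharmonic on $S$, or identically $-\infty$.
\end{prop}

For a product family, Berman--Berndtsson \cite{BB} proved that the Mabuchi functional is subharmonic along solutions of the homogeneous Monge--Amp\`ere equation. For a general family we approximate $\lambda$ by the pairing $\la(K_{X/S}+\beta L)^{n+1}\ra$ with $\beta$ large, which is positive by Schumacher \cite{Sch} and P\u aun \cite{Pau}. Hattori \cite{Hat} used such adjoint pairings to prove positivity of $\lambda$. Theorem \ref{thm-finite} follows quickly from Proposition \ref{prop-psh}.

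The second ingredient, Proposition \ref{prop-compare}, replaces the Mabuchi functional by a min-max expression over a fixed finite-dimensional group. The error is small uniformly up to the boundary of $S$. We use the regularized entropy of Berman \cite{Ber} and Darvas--Zhang \cite{DZ}, and we control Bergman approximation by entropy as Li does in \cite{Li}. We arrange the expression to be the logarithm of a semialgebraic function. The \L ojasiewicz inequality then turns local bounds into logarithmic bounds at infinity. In particular, coercivity holds uniformly on a Zariski open set; Dervan \cite{Der} had shown that the cscK condition is very general. Theorems \ref{thm-approx} and \ref{thm-main} follow from these bounds.

\section{Preliminaries}

We work over $\mathbb C$.

\subsection*{Notations and conventions}
\begin{enumerate}[(i)]
\item Line bundles and metrics are written additively. A weight $\phi$ gives the norm $|\sigma|^2e^{-\phi}$, and $dd^c\phi$ represents the first Chern class. A weight $\kappa$ on the canonical bundle is identified with the volume form $e^\kappa$. A \emph{Fubini--Study weight} has the form $\log\sum|\sigma_i|^2$, where the sections $\sigma_i$ have no common zero.
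\item A function $h$ from a semialgebraic set to $[-\infty,\infty]$ is \emph{tame} if $e^h$ is semialgebraic. Rational linear combinations of finite tame functions are tame. By the Tarski--Seidenberg theorem, so are suprema and infima over semialgebraic parameters. A function is \emph{almost tame} if it differs from a tame function by a bounded one.
\item If $S\subset\mathbb C^r$ is closed, we put $g(s)=1+\log(1+|s|^2)$. Let $T\to S$ be proper and semialgebraic, and let $h$ be almost tame and locally bounded on $T$. Then
\begin{equation}\label{eq-loj}
|h|\le Cg .
\end{equation}
Indeed, for $h$ tame, $t\mapsto\sup_{|s|\le t}e^{|h|}$ is a finite semialgebraic function of one variable, so it has polynomial growth.
\end{enumerate}

\subsection{Deligne pairings and the CM line bundle}
Smooth weights $\phi_i$ on line bundles $L_0,\dots,L_n$ on $X$ induce a weight $\la\phi_0,\dots,\phi_n\ra$ on the Deligne pairing $\la L_0,\dots,L_n\ra$ (see \cite{Zh}). It is symmetric and multilinear, and its curvature is $\pi_*\bigwedge_i dd^c\phi_i$. Adding a function $f$ to the first weight adds $\int_{X_s}f\bigwedge_{i\ge1}dd^c\phi_i$.

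\begin{de}\label{de-cm}
Put $K=K_{X/S}$, $V=L_s^n$ and $\mu=-nK_s\cdot L_s^{n-1}/V$. The \emph{CM line bundle} is
\[
\lambda=\frac1V\Bigl(\la K,L^n\ra+\frac{\mu}{n+1}\la L^{n+1}\ra\Bigr).
\]
For a smooth positive weight $\phi$ on $L_s$, put $\MA(\phi)=V^{-1}(dd^c\phi)^n$ and
\[
\mathsf M(\phi)=\frac1V\Bigl(\la\log\MA(\phi),\phi^n\ra+\frac{\mu}{n+1}\la\phi^{n+1}\ra\Bigr),\qquad \Phi(s)=\inf_\phi\mathsf M(\phi).
\]
\end{de}

Thus $\mathsf M$ is the Mabuchi functional, regarded as a weight on $\lambda_s$. Neither $\lambda$ nor $\Phi$ changes when $L$ is replaced by a multiple. CscK metrics minimize $\mathsf M$ by \cite{BB}. Hence $\Phi$ is smooth on $U$, and by the fiber integral formula of \cite{FS} its curvature is the Weil--Petersson form, up to a positive constant that we normalize to be one.

The following relation with resultants is standard (cf.\ \cite{Zh}). Sections $\sigma_i$ of globally generated bundles $L_{i,s}$ define an element $\mathrm{Res}(\sigma_0,\dots,\sigma_n)$ of $\la L_0,\dots,L_n\ra_s$. It depends algebraically on $s$ and polynomially on the $\sigma_i$, and it vanishes exactly when they have a common zero. We have
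\begin{equation}\label{eq-norm}
\log\|\mathrm{Res}\|^2=\sum_{i=0}^n\int_{\{\sigma_{i+1}=\dots=\sigma_n=0\}}\log\|\sigma_i\|^2\bigwedge_{j<i}dd^c\phi_j .
\end{equation}

\begin{lem}\label{lem-res}
Let $\phi_i=\log\sum_j|\sigma_{ij}|^2$ be Fubini--Study weights, and trivialize the Deligne pairing. Let $\mathsf N$ be the norm of the coefficient vector of the polynomial $z\mapsto\mathrm{Res}(\sum_jz_{0j}\sigma_{0j},\dots,\sum_jz_{nj}\sigma_{nj})$. Then $\la\phi_0,\dots,\phi_n\ra=\log\mathsf N^2+O(1)$. The error depends only on the intersection numbers of the $L_i$ and the numbers of sections.
\end{lem}

\begin{proof}
Let $z$ be a standard Gaussian vector. The mean of $\log\|\sum_jz_{ij}\sigma_{ij}(x)\|^2$ is a universal constant, so the mean of \eqref{eq-norm} depends only on intersection numbers. Up to this constant, the weight is therefore the mean of $\log|\mathrm{Res}|^2$. For polynomials of fixed degree in a fixed number of variables, that mean is $\log\mathsf N^2+O(1)$.
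\end{proof}

\subsection{Energy functionals}
Fix a fiber and a smooth positive weight $\phi_0$ on it. Put $\omega=dd^c\phi_0$, $\nu=\MA(\phi_0)$ and $\kappa_0=\log\nu$. Let $\mathcal H$ be the space of K\"ahler potentials. For bounded $\omega$-psh functions $u,w$, put $\omega_u=\omega+dd^cu$, $\MA(u)=V^{-1}\omega_u^n$ and
\begin{gather*}
E(u)=\frac1{(n+1)V}\sum_{j=0}^n\int u\,\omega^j\omega_u^{n-j},\qquad J(u)=\int u\,d\nu-E(u),\\
I(u,w)=\int(u-w)(\MA(w)-\MA(u)),\qquad \Ent(u)=\int\log\frac{\MA(u)}{\nu}\,\MA(u),\\
R(u)=\mu E(u)+\frac1V\sum_{j=0}^{n-1}\int u\,dd^c\kappa_0\wedge\omega^j\omega_u^{n-1-j}.
\end{gather*}
Then $M(u):=\Ent(u)+R(u)$ equals $\mathsf M(\phi_0+u)-\mathsf M(\phi_0)$, and this formula extends $\mathsf M$ to bounded psh weights. The extension has the same infimum by \cite{BDL1}. The functional $E$ is increasing and concave. For bounded $f$ we have the entropy inequality
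\begin{equation}\label{eq-ent}
\int f\,\MA(u)\le\Ent(u)+\log\int e^fd\nu .
\end{equation}

We use the following estimates, in which $C$ and $\alpha\in(0,1)$ depend only on $n$ (see \cite[\S1]{BBEGZ} and \cite[Appendix A]{BBJ}):
\begin{gather}
\tfrac1{n+1}I(u,w)\le E(w)-E(u)-\int(w-u)\MA(w)\le I(u,w),\label{eq-IJ}\\
I(u,w)\le C\bigl(I(u,v)+I(v,w)\bigr),\label{eq-tri}\\
\Bigl|\int(u-w)(\MA(v)-\MA(v'))\Bigr|\le C\,I(u,w)^\alpha B^{1-\alpha}.\label{eq-hol}
\end{gather}
Here $B$ is the maximum of $J$ on $u,w,v,v'$.

The \emph{coercivity threshold} of the fiber over $s$ is
\[
\sigma(s)=\sup\{\delta\in\mathbb R\mid M-\delta J\text{ is bounded below on }\mathcal H\}.
\]

\begin{thm}\label{thm-known}
\begin{enumerate}
\item {\rm(\cite{BDL2}, \cite{CC})} We have $\sigma(s)>0$ if and only if $(X_s,L_s)$ has a cscK metric and a finite automorphism group. By the implicit function theorem, such points form a Euclidean open subset of $U$.
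\item {\rm(\cite{Li}, \cite{BJ})} $\sigma(s)$ is the infimum of $M^{\mathrm{NA}}/J^{\mathrm{NA}}$ over nonconstant non-Archimedean potentials of finite energy. In particular, it does not change when $(X_s,L_s)$ is conjugated by a field automorphism of $\mathbb C$.
\end{enumerate}
\end{thm}

Statement (2) combines three facts. The threshold is computed by slopes along geodesic rays \cite[\S2]{BBJ}. Rays of finite Mabuchi slope are maximal \cite{Li}. The slope along a maximal ray is $M^{\mathrm{NA}}$ \cite{BJ}.

\section{Finiteness of the volume}

\begin{proof}[Proof of Proposition \ref{prop-psh}]
A smooth positive weight on one fiber extends to nearby fibers, so $\Phi$ is upper semicontinuous. It remains to prove the mean value inequality on a closed holomorphic disc $\Delta$ in $S$. Let $Y\to\Delta$ be the induced family, and trivialize all pairings $\la K^i,L^{n+1-i}\ra$ on $\Delta$. We write $\oint$ for the mean over $\partial\Delta$.

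Let $h>\Phi$ be a continuous function on $\partial\Delta$, and let $\eta>0$. Near each point of $\partial\Delta$ there is a smooth family of positive weights with $\mathsf M<h$. We join finitely many such families by convex combinations on very short arcs, extend over $\Delta$, and add a large multiple of $|t|^2-1$. This gives a smooth weight $\phi_1$ on $L|_Y$ with $dd^c\phi_1>0$ on $Y$ and $\oint\mathsf M(\phi_1)\le\oint h+\eta$. It therefore suffices to prove
\begin{equation}\label{eq-mean}
\Phi(0)\le\oint\mathsf M(\phi_1).
\end{equation}

For $0<\epsilon\le1$, the Dirichlet problem
\[
(dd^c\phi_\epsilon)^{n+1}=\epsilon^{n+1}(dd^c\phi_1)^{n+1},\qquad \phi_\epsilon=\phi_1\text{ on }\partial Y,
\]
has a smooth positive solution, because $\phi_1$ is a subsolution \cite{Bou}. The differences $\phi_\epsilon-\phi_1$ are uniformly bounded by the maximum principle. For $\epsilon'\le\epsilon$, the comparison principle gives
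\[
(1-\epsilon)\phi_{\epsilon'}+\epsilon\phi_1\le\phi_\epsilon\le\phi_{\epsilon'}.
\]
Hence $|\phi_\epsilon-\phi_{\epsilon'}|\le C\epsilon$, and $\phi_\epsilon$ converges uniformly as $\epsilon\to0$ to a continuous psh weight $\phi_{\lim}$.

Let $\beta$ be a large integer, and put $\phi=\phi_{\beta^{-2}}$. By the Aubin--Yau theorem there is a smooth, fiberwise positive weight $\psi$ on $K+\beta L$ such that on each fiber
\[
\frac{(dd^c\psi)^n}{(K_s+\beta L_s)^n}=e^{\kappa_\beta},\qquad\text{where }\kappa_\beta:=\psi-\beta\phi .
\]
Since $dd^c\phi\ge0$ on $Y$, the theorem of Schumacher and P\u aun \cite{Sch,Pau} gives $dd^c\psi\ge0$ on $Y$.

Fix a smooth weight $\kappa$ on $K$, and write $\kappa_\beta=\kappa+f$. We claim that
\begin{equation}\label{eq-small}
\sup_Y|f|=o(\beta).
\end{equation}
Fix $\epsilon>0$, and consider the function $\psi-\beta\phi_\epsilon-\kappa=f+\beta(\phi-\phi_\epsilon)$ on a fiber. At a maximum point we have $dd^c\psi\le\beta dd^c\phi_\epsilon+dd^c\kappa$, so $f\le C_\epsilon$ there. Likewise $f\ge-C_\epsilon$ at a minimum point once $\beta$ is large. Thus $|f|\le C_\epsilon+C\beta\epsilon$ everywhere, which proves \eqref{eq-small}.

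Put $a_j=\la\kappa_\beta,(\psi/\beta)^j,\phi^{n-j}\ra$ and
\[
F=\sum_{j=0}^na_j+\mu\la\phi^{n+1}\ra=\beta^{-n}\la\psi^{n+1}\ra+(\mu-\beta)\la\phi^{n+1}\ra .
\]
The first term on the right is subharmonic, and the Laplacian of the second is $O(\beta^{1-2(n+1)})$. Hence
\begin{equation}\label{eq-F}
F(0)\le\oint F+o(1).
\end{equation}

Next we compare the $a_j$. Let $T_j$ denote the list $(\psi/\beta)^j,\phi^{n-1-j}$, and also the product of its curvature forms on a fiber. Then
\[
\beta(a_{j+1}-a_j)=\la\kappa,\kappa,T_j\ra+2\int f\,dd^c\kappa\wedge T_j+\int f\,dd^cf\wedge T_j .
\]
The weights $\phi$ and $\psi/\beta$ stay at bounded distance from $\phi_1$ and $\phi_1+\kappa/\beta$, so the first term is bounded. The second is $o(\beta)$ by \eqref{eq-small}, and the third is nonpositive. Therefore $a_n-o(1)\le a_j\le a_0+o(1)$ for all $j$, uniformly on $\Delta$.

On $\partial\Delta$ we have $\phi=\phi_1$. Since $e^{\kappa_\beta}$ is a probability measure, Jensen's inequality gives $a_0\le\la\log\MA(\phi_1),\phi_1^n\ra$. Hence $F\le(n+1)V\,\mathsf M(\phi_1)+o(1)$ there.

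Over $0$ we have
\[
a_n=\la\kappa,(\psi/\beta)^n\ra+(V+o(1))\int fe^{\kappa_\beta}.
\]
By \eqref{eq-small}, $(\psi-\kappa)/\beta$ converges uniformly to $\phi_{\lim}$. So the first term tends to $\la\kappa,\phi_{\lim}^n\ra$, and $e^{\kappa_\beta}$ tends weakly to $\MA(\phi_{\lim})$. The integral is the entropy of $e^{\kappa_\beta}$ relative to $e^\kappa$, which is lower semicontinuous. Thus
\[
\liminf_{\beta\to\infty}F(0)\ge(n+1)V\,\mathsf M(\phi_{\lim}|_{Y_0})\ge(n+1)V\,\Phi(0).
\]
Together with \eqref{eq-F}, this proves \eqref{eq-mean}.
\end{proof}

\begin{de}\label{de-standard}
The family is \emph{in standard form} if $S\subset\mathbb C^r$ is closed, $X\subset\mathbb P^N\times S$, $L=\mathcal O(1)$, and $\la L^{n+1}\ra$ and $\la K,L^n\ra$ are trivialized. We then take $\phi_0=\log|z|^2$ on every fiber.
\end{de}

Any family can be put in standard form by shrinking $S$ and replacing $L$ by a multiple. In local coordinates on a fiber,
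\begin{equation}\label{eq-gauss}
\kappa_0+(n+1)\phi_0=\log|z\wedge\partial_1z\wedge\dots\wedge\partial_nz|^2+\text{const}.
\end{equation}
This is a Fubini--Study weight on $K+(n+1)L$. By Lemma \ref{lem-res}, the smooth function $\mathsf M(\phi_0)$ on $S$ is almost tame.

\begin{proof}[Proof of Theorem \ref{thm-finite}]
We may assume that $U\ne\emptyset$, so that $\Phi$ is psh. Shrinking $S$ does not change the integral, so we may also assume standard form. Then $\Phi\le\mathsf M(\phi_0)\le Cg$ by \eqref{eq-loj}. Take a smooth compactification of $S$ that maps to $\mathbb P^r$, and let $D$ be the pullback of the hyperplane at infinity. Then $\Phi$ extends to a psh weight on $\mathcal O(CD)$. The non-pluripolar mass of a psh weight is at most the volume of the line bundle \cite{BEGZ}. Hence $\int_U\WP^m\le(CD)^m$.

For the second assertion, work locally on $\overline S$. Take a Fubini--Study weight $\phi$ from a relative embedding, and a smooth weight $\kappa$ on $K_{\overline X/\overline S}$. The morphism is smooth in codimension one, so wedge products of $n$ coordinate differentials are regular sections of $K_{\overline X/\overline S}$. Hence $\log\MA(\phi)\le\kappa+C$. Deligne pairings of smooth weights are continuous on $\overline S$ by \cite{Mor}. So $\Phi$ is locally bounded above as a weight on $\overline\lambda$, and it extends to a psh weight. We conclude by \cite{BEGZ} as before.
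\end{proof}

\section{Semialgebraic approximation of the Mabuchi functional}

In this section the family is in standard form, and we write $g$ for $g(s)$. All constants are independent of $s$ and of the potentials.

Fix $a$ such that $(a-n-1)L-K$ is globally generated, and let $\vartheta$ be a Fubini--Study weight on it given by algebraic sections. Define $v_0$ by
\[
\kappa_0+(n+1)\phi_0+\vartheta=a(\phi_0+v_0).
\]
Then $|v_0|\le Cg$ by \eqref{eq-loj}. By \eqref{eq-gauss}, the form $\chi=dd^c\kappa_0+(n+1)\omega$ satisfies $0\le\chi\le a\omega_{v_0}$.

Let $p>a$ be so large that the forms of degree $p$ surject onto every $H^0(X_s,pL_s)$, and that these spaces have constant dimension $N_p$. Put
\[
\theta=1-a/p,\qquad \eta_p=(\log p)/p .
\]
Let $G_p$ be the general linear group of the space of forms of degree $p$. We regard $A\in G_p$ as a basis $(\sigma_i)$ of that space and put
\[
u_A=\frac1p\log\sum_i\frac{|\sigma_i|^2}{|z|^{2p}}.
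\]
Let $\mathcal B\subset\mathcal H$ be the set of restrictions of these functions to $X_s$.

\begin{lem}\label{lem-berg}
For every continuous $\omega$-psh function $u$ on $X_s$ there is $u_*\in\mathcal B$ with
\[
u_*\ge\theta u-\frac{Cg}{p},\qquad\int e^{p(u_*-\theta u)}d\nu=N_p,
\]
where $C$ is independent of $p$. Moreover, $\sup u-\int u\,d\nu\le Cg$.
\end{lem}

\begin{proof}
Define $u_*$ by an orthonormal basis of $H^0(X_s,pL_s)$ for the norm $\int|\sigma|^2e^{-p\phi_0-p\theta u}d\nu$. Lifting this basis and adding a basis of the forms that vanish on $X_s$ shows that $u_*\in\mathcal B$. The integral identity is clear.

The weight $p\theta(\phi_0+u)+(n+1)\phi_0+\vartheta$ on $pL-K$ has curvature at least $(n+1)\omega$. Its $L^2$ density differs from ours by the factor $e^{-av_0}$. Given $x\in X_s$, choose $n$ linear forms of norm one that vanish at $x$, meet $X_s$ transversally, and have almost orthonormal differentials at $x$. The Ohsawa--Takegoshi--Manivel theorem \cite{Dem} extends a prescribed value at $x$, and zero at the other intersection points, with a constant depending only on $n$ and $V$. This gives the lower bound for $u_*$.

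For the last assertion, fix $p$. Let $\sigma\in H^0(X_s,pL_s)$ satisfy $\sup\|\sigma\|=1$. Average \eqref{eq-norm} for $\mathrm{Res}(\ell_1,\dots,\ell_n,\sigma)$ over Gaussian linear forms $\ell_i$. As in Lemma \ref{lem-res}, this shows that $\int\log\|\sigma\|^2d\nu$ is almost tame in $(s,\sigma)$. It is locally bounded, because this polynomial in the $\ell_i$ is nonzero. So it is at least $-Cg$ by \eqref{eq-loj}. Applying this to the basis element of largest supremum norm gives $\sup u_*\le\int u_*d\nu+Cg$. If $\int u\,d\nu=0$, then $\int u_*d\nu\le C$ by Jensen's inequality. Hence $\theta\sup u\le Cg$.
\end{proof}

Put $\mathsf d(u,w)=I(u,w)+\int|u-w|\,\MA(w)$.

\begin{lem}\label{lem-cont}
For every $\epsilon>0$ there is $C_\epsilon$ such that continuous $\omega$-psh functions $u,w$ satisfy
\[
|J(u)-J(w)|+|R(u)-R(w)|\le\epsilon\bigl(\min\{J(u),J(w)\}+g\bigr)+C_\epsilon\mathsf d(u,w).
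\]
Moreover, $|R(u)|\le C(J(u)+g)$.
\end{lem}

\begin{proof}
Write $\mathsf d=\mathsf d(u,w)$. Both differences are fixed linear combinations of integrals of $u-w$ against products of $\omega,\omega_u,\omega_w,\chi$. They are therefore bounded by $C\int|u-w|\MA(v)$, where $v=(u+w+v_0)/4$.

Put $y=\max\{u,w\}$. Then $I(y,w)\le\int(y-w)\MA(w)\le\mathsf d$, and $I(y,u)\le C\mathsf d$ by \eqref{eq-tri}. Since $|u-w|=(y-u)+(y-w)$, estimate \eqref{eq-hol} gives
\[
\int|u-w|\MA(v)\le\mathsf d+C\mathsf d^\alpha B^{1-\alpha}.
\]
Here $B\le C(\min\{J(u),J(w)\}+g+\mathsf d)$, by \eqref{eq-IJ}, \eqref{eq-tri} and the convexity of $J$. Young's inequality proves the first assertion.

For the second, take $w=0$ and normalize $\sup u=0$. Then $\mathsf d\le C(J(u)+g)$ by Lemma \ref{lem-berg}.
\end{proof}

For $\beta>0$ and a smooth $\omega$-psh function $v$, define
\[
\Ent_\beta(v)=\sup_{w\in\mathcal B}\Bigl(\beta\bigl(E(w)-\theta E(v)\bigr)-\log\int e^{\beta(w-\theta v)}d\nu\Bigr),\qquad M_\beta=\Ent_\beta+R .
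\]
Both are unchanged when a constant is added to $v$. To measure errors we use
\[
b(u)=\max\{M(u),0\}+J(u)+g,\qquad b_\beta(v)=\max\{M_\beta(v),0\}+J(v)+g.
\]
Lemma \ref{lem-cont} gives $\Ent\le Cb$ and $\Ent_\beta\le Cb_\beta$.

\begin{lem}\label{lem-tame}
Let $\beta>0$ and $q\in(0,1)$ be rational. The functions $E(u_A)$, $J(u_A)$ and $R(u_A)$ are almost tame on $S\times G_p$. There is a tame function $H$ on $S\times G_p$ with
\[
\Ent_\beta(u_A)-O(1)\le H(s,A)\le q^{-1}\Ent_{q\beta}(u_A)+O(1).
\]
\end{lem}

\begin{proof}
By \eqref{eq-gauss}, the three functions are rational combinations of Deligne pairings of Fubini--Study weights. So Lemma \ref{lem-res} applies to them.

We now replace the integral in $\Ent_\beta$ by a semialgebraic quantity. Give $[-1,1]$ the uniform probability measure. For a bounded function $F\ge0$ on it, put $\mathsf wF=\sup_{t>0}t\,|\{F>t\}|$. Then
\begin{equation}\label{eq-weak}
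\mathsf wF\le\int F,\qquad\int F^q\le(1-q)^{-1}(\mathsf wF)^q .
\end{equation}
The length of a semialgebraic subset of the line depends semialgebraically on parameters. Hence so does $\mathsf wF$.

A point $y$ of the cube $[-1,1]^{2n(N+1)}$ defines $n$ linear forms on $\mathbb P^N$. For a continuous function $f>0$ on $X_s$, let $Tf(y)$ be the mean of $f$ over their common zeros if there are exactly $V$ of these, and $0$ otherwise. The measure that the cube induces on $n$-tuples of hyperplanes is comparable to the unitarily invariant one. By Crofton's formula, $\int Tf\,dy$ is thus comparable to $\int f\,d\nu$, with constants depending only on $n$ and $N$.

Let $Wf$ be obtained by applying $\mathsf w$ to $Tf$ in each coordinate in turn. By \eqref{eq-weak} and the inequality $T(f^q)\le(Tf)^q$,
\[
q^{-1}\log\int f^qd\nu-O(1)\le\log Wf\le\log\int f\,d\nu+O(1).
\]
Define $H$ by the formula for $\Ent_\beta(u_A)$, with the integral replaced by $W$ and with $E$ replaced by a tame function at bounded distance from it. Then $H$ is tame and satisfies the stated bounds.
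\end{proof}

The next proposition is the key estimate.

\begin{prop}\label{prop-compare}
For every $\epsilon>0$ there are $\beta$, $p$, a constant $C_\epsilon$ and tame functions $\widehat M,\widehat J$ on $S\times G_p$ with the following properties.
\begin{enumerate}
\item $M_\beta(u_A)\le\widehat M(s,A)+C_\epsilon$ and $|J(u_A)-\widehat J(s,A)|\le C_\epsilon$.
\item For every continuous $\omega$-psh function $u$ of finite entropy there is $A\in G_p$ with
\[
\widehat M(s,A)\le M(u)+\epsilon b(u)+C_\epsilon,\qquad|J(u_A)-J(u)|\le\epsilon b(u).
\]
\item For every smooth $\omega$-psh function $v$ there is $w\in\mathcal H$ with
\[
M(w)\le M_\beta(v)+\epsilon b_\beta(v),\qquad|J(w)-J(v)|\le\epsilon b_\beta(v).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We choose $q$ close to $1$, then $\beta$ large, and finally $p$ large. The constants $C$ below do not depend on these choices. Let $\widehat J$ and $\widehat R$ be tame functions at bounded distance from $J(u_A)$ and $R(u_A)$, and put $\widehat M=H+\widehat R$. Then (1) holds by Lemma \ref{lem-tame}.

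We prove (2). Normalize $\sup u=0$, and write $b=b(u)$ and $v=u_*=u_A$. By Lemma \ref{lem-berg},
\[
\int|u|\,\MA(u)\le-(n+1)E(u)\le Cb .
\]
By \eqref{eq-ent}, $p\int(v-\theta u)\MA(u)\le\Ent(u)+\log N_p$. Since $v-\theta u\ge-Cg/p$, these bounds give
\[
\int|v-u|\,\MA(u)+\int|\theta v-u|\,\MA(u)\le C\eta_pb .
\]
As $u\le0$, we also have $v\ge u-Cg/p$. This has two consequences:
\[
I(v,u)\le\int(v-u+Cg/p)\MA(u)\le C\eta_pb,\qquad\theta E(v)\ge E(u)-Cg/p .
\]
In particular $\mathsf d(v,u)\le C\eta_pb$. For any $w\in\mathcal B$, concavity gives $E(w)-E(u)\le\int(w-u)\MA(u)$. Hence
\[
E(w)-\theta E(v)\le\int(w-\theta v)\MA(u)+C\eta_pb .
\]
Multiplying by $q\beta$ and using \eqref{eq-ent}, we obtain $\Ent_{q\beta}(v)\le\Ent(u)+C\beta\eta_pb$. Now (2) follows from Lemmas \ref{lem-cont} and \ref{lem-tame}.

We prove (3). Put $\beta'=\theta\beta/(1-\beta/p)$, which is at least $\beta/2$. By the Aubin--Yau theorem there is $w\in\mathcal H$ with $\MA(w)=e^{\beta'(w-v)}\nu$. Put $\mathsf e=\beta'(E(w)-E(v))$. Since $\Ent(w)=\beta'\int(w-v)\MA(w)$, estimate \eqref{eq-IJ} gives
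\[
\Ent(w)+\frac{\beta'}{n+1}I(v,w)\le\mathsf e .
\]
Also $\beta'\int|w-v|\MA(w)\le\Ent(w)+1$, because $t|\log t|\le t\log t+1$ for $t>0$. Thus
\[
\Ent(w)\le\mathsf e,\qquad\mathsf d(v,w)\le C(\mathsf e+1)/\beta .
\]

It remains to bound $\mathsf e$. We have
\[
e^{\beta(w_*-\theta v)}=\bigl(e^{\beta'(w-v)}\bigr)^{1-\beta/p}\bigl(e^{p(w_*-\theta w)}\bigr)^{\beta/p},
\]
so H\"older's inequality bounds its integral by $N_p^{\beta/p}$. By concavity, $E(w_*)\ge\theta E(w)-Cg/p$. Testing the supremum that defines $\Ent_\beta(v)$ with $w_*$ gives
\[
\Ent_\beta(v)\ge(1-\beta/p)\,\mathsf e-C\beta\eta_pg .
\]
Hence $\mathsf e\le\Ent_\beta(v)+C\beta\eta_pb_\beta(v)$ and $\mathsf d(v,w)\le Cb_\beta(v)/\beta$. Now (3) follows from Lemma \ref{lem-cont}.
\end{proof}

\section{The volume formula}

We keep the family in standard form. First we show that coercivity is locally uniform. Pan--T\^o--Trusiani \cite{PTT} proved a result of this kind for one-parameter families; here it follows from Proposition \ref{prop-compare}.

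\begin{lem}\label{lem-local}
Let $0<\delta<1$ and $\sigma(s)>4\delta$. Then there is $k\ge0$ such that $M\ge3\delta J-k$ on all fibers near $s$.
\end{lem}

\begin{proof}
Otherwise there are $s_i\to s$ and K\"ahler potentials $u_i$ on $X_{s_i}$ with $\sup u_i=0$ and $M(u_i)-3\delta J(u_i)\to-\infty$. Since $M\ge-C(J+g)$, we have $-E(u_i)\ge J(u_i)\to\infty$.

Fix $T>0$. Along the weak geodesic from $0$ to $u_i$, the supremum stays zero, $E$ is affine and $M$ is convex \cite{BB,BBJ}. The point of the geodesic where $E=-T$ therefore has $M\le3\delta T$ and $J=T+O(1)$. Here and below, $O(1)$ is independent of $i$ and $T$. Apply Proposition \ref{prop-compare} with $\epsilon$ much smaller than $\delta$. By (1) and (2) there is $v_i\in\mathcal B$ on $X_{s_i}$ with $\sup v_i=0$ and
\begin{equation}\label{eq-vi}
M_\beta(v_i)\le(3\delta+4\epsilon)T+O(1),\qquad|J(v_i)-T|\le4\epsilon T+O(1).
\end{equation}

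The sections of $pL_{s_i}$ that define $v_i$ are bounded. After passing to a subsequence, they converge to sections of $pL_s$. If the limits had a common zero, Lemma \ref{lem-res} would give $E(v_i)\to-\infty$, contrary to \eqref{eq-vi} and Lemma \ref{lem-berg}. So $v_i$ converges smoothly to a smooth $\omega$-psh function $v$ on $X_s$. Since $M_\beta$ is a supremum of functionals that are continuous under this convergence, $v$ also satisfies \eqref{eq-vi}.

By Proposition \ref{prop-compare}(3), there is $w\in\mathcal H$ on $X_s$ with
\[
M(w)\le(3\delta+C\epsilon)T+O(1),\qquad J(w)\ge(1-C\epsilon)T-O(1),
\]
where $C$ is an absolute constant. Letting $T\to\infty$ contradicts $\sigma(s)>4\delta$.
\end{proof}

\begin{prop}\label{prop-coercive}
Suppose that $\sigma>0$ at some point. After replacing $S$ by a dense affine open subset, there are $\delta,C>0$ such that $M\ge\delta J-Cg$ on every fiber.
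\end{prop}

\begin{proof}
Given a rational $\delta\in(0,1)$, apply Proposition \ref{prop-compare} with $\epsilon$ much smaller than $\delta$. Consider the tame function
\[
h_\delta(s)=\inf_{A\in G_p}\bigl(\widehat M(s,A)-2\delta\widehat J(s,A)\bigr).
\]
For $k\ge0$ we have the following two implications.
\begin{enumerate}[(a)]
\item If $M\ge3\delta J-k$ on $X_s$, then $h_\delta(s)\ge-k-Cg$.
\item If $h_\delta(s)\ge-k$, then $M\ge\delta J-k-Cg$ on $X_s$.
\end{enumerate}
Indeed, in (a), property (3) gives $M_\beta+4\epsilon b_\beta\ge3\delta J-k$ on $\mathcal B$. Hence $M_\beta\ge2\delta J-k-g$, and we conclude by (1). In (b), properties (1) and (2) give $M+3\epsilon b\ge2\delta J-k-C$, which implies the claim.

Let $\Bbbk\subset\mathbb C$ be a countable algebraically closed field over which the family is defined. Call a point of $S$ \emph{generic} if it lies on no proper subvariety defined over $\Bbbk$. Generic points are dense, so $\sigma>0$ at one of them by Theorem \ref{thm-known}(1). They are all conjugate under $\mathrm{Aut}(\mathbb C/\Bbbk)$. By Theorem \ref{thm-known}(2), there is a rational $\delta_1\in(0,1)$ with $\sigma>3\delta_1$ at every generic point.

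By (a), the semialgebraic set $\{h_{\delta_1}=-\infty\}$ lies in a countable union of proper subvarieties. It is a finite union of connected real analytic manifolds. Each of these lies in a single subvariety, by Baire's theorem and analytic continuation. After shrinking $S$, we may thus assume by (b) that $\sigma\ge\delta_1$ everywhere.

Put the new family in standard form and take $\delta=\delta_1/5$. By Lemma \ref{lem-local} and (a), the tame function $\min\{h_\delta,0\}$ is locally bounded. Hence $h_\delta\ge-Cg$ by \eqref{eq-loj}, and (b) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-approx}]
By Theorem \ref{thm-known}(1), the hypothesis survives shrinking $S$. So we may assume that $S=S^\circ$ is as in Proposition \ref{prop-coercive}. Then $U=S$, and $\Phi=\mathsf M(\phi_0)+\inf M$ is smooth.

\emph{Step 1. For every $\epsilon>0$ there is a tame function $h$ with $|\Phi-h|\le\epsilon g+O(1)$.}

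Apply Proposition \ref{prop-compare} with small $\epsilon$, and put $h_0=\inf_A\widehat M$. The constants $C$ in this step do not depend on $\epsilon$. If $M(u)\le0$, then $b(u)\le Cg$ by Proposition \ref{prop-coercive}. Since $M(0)=0$, property (2) gives
\[
h_0\le\inf M+C\epsilon g+C_\epsilon .
\]
Conversely, let $v\in\mathcal B$ satisfy $M_\beta(v)\le0$, and take $w$ as in (3). Then
\[
\delta J(v)-\epsilon(J(v)+g)-Cg\le M(w)\le\epsilon(J(v)+g).
\]
Hence $b_\beta(v)\le Cg$, and so $\inf M\le M_\beta(v)+C\epsilon g$. The last inequality is trivial when $M_\beta(v)>0$. By (1), we get $\inf M\le h_0+C\epsilon g+C_\epsilon$. Since $\mathsf M(\phi_0)$ is almost tame, Step 1 follows.

\emph{Step 2. $\Phi$ varies slowly on polynomially small balls.}

Resolve the closure of $S$ in $\mathbb P^r$ by blowing up at infinity, so that the boundary of the resulting variety $\overline S$ has simple normal crossings. The boundary supports an ample divisor. Let $D$ be the pullback of the hyperplane at infinity; then $g$ is a Green function for $D$. Give $\overline S$ the chordal distance of a projective embedding, which is semialgebraic.

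Let $\epsilon$ be rational, and let $|\Phi-h|\le\epsilon g+c$ with $h$ tame. Let $\rho(s)$ be the supremum of the radii $\rho\le\frac12\mathrm{dist}(s,\overline S\setminus S)$ such that
\[
|h(t)-h(s)|\le\epsilon(g(s)+g(t))+2c+1\qquad\text{for all }t\in B(s,\rho).
\]
This function is semialgebraic. Since $\Phi$ is continuous, it is locally bounded away from zero. So $-\log\rho\le C_\epsilon g$ by \eqref{eq-loj}. On $B(s,\rho(s))$ we have $g(t)=g(s)+O(1)$, and therefore
\begin{equation}\label{eq-osc}
|\Phi(t)-\Phi(s)|\le4\epsilon g(s)+O(1).
\end{equation}

\emph{Step 3. Bergman approximation on the base.}

The function $\Phi$ extends to a psh weight on $\mathcal O(c_0D)$ for some integer $c_0$. Let $D'$ be a sufficiently ample divisor supported on the boundary. Let $g'$ be a Green function for $D'$ with positive curvature, so that $|g'|\le Cg$. Let $(f_i)$ be an orthonormal basis of the square integrable sections of $lc_0D+D'$ for the norm $\int|f|^2e^{-l\Phi-g'}dV$, where $dV$ is a volume form on $\overline S$. The $f_i$ are regular functions on $S$.

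As in Demailly's approximation theorem \cite{Dem}, the Ohsawa--Takegoshi theorem and the mean value inequality give
\[
l\Phi(s)+g'(s)-C\le\log\sum_i|f_i(s)|^2\le\sup_{B(s,\rho(s))}(l\Phi+g')-2m\log\rho(s)+C,
\]
with $C$ independent of $l$. By \eqref{eq-osc}, the function $l^{-1}\log\sum|f_i|^2$ differs from $\Phi$ by at most $(4\epsilon+C_\epsilon/l)g+O(1)$. We conclude by taking $l$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Since $\Phi$ is locally bounded above, a bounded section over $S^\circ$ extends to $S$. The inequality $\log|f|^2\le l\Phi+C$ persists there, because both sides are psh. We may therefore assume that $S=S^\circ$.

For rational $\epsilon\in(0,1)$, let $\Phi_\epsilon$ be the approximation given by Theorem \ref{thm-approx}. Its defining functions have no common zero on $S$. After a further blow-up of the boundary, $\Phi_\epsilon$ is a smooth semipositive Green function for a nef $\mathbb Q$-divisor $P_\epsilon$ supported on the boundary. Since $\Phi_\epsilon\le(c_0+1)g+O(1)$, the divisor $(c_0+1)D-P_\epsilon$ is effective. So the numbers $P_\epsilon^j\cdot D^{m-j}$ are bounded independently of $\epsilon$.

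From $|\Phi-\Phi_\epsilon|\le\epsilon g+O(1)$ we get
\[
H^0\bigl(\lfloor l(P_\epsilon-\epsilon D)\rfloor\bigr)\subset H^0_{\mathrm b}(S,l\lambda)\subset H^0\bigl(\lfloor l(P_\epsilon+\epsilon D)\rfloor\bigr).
\]
We have $\mathrm{vol}(P_\epsilon+\epsilon D)=(P_\epsilon+\epsilon D)^m$. Siu's inequality \cite[Theorem 2.2.15]{Laz} gives $\mathrm{vol}(P_\epsilon-\epsilon D)\ge P_\epsilon^m-m\epsilon P_\epsilon^{m-1}\cdot D$. Hence the upper and lower limits of $m!\,l^{-m}\dim H^0_{\mathrm b}(S,l\lambda)$ are both $P_\epsilon^m+O(\epsilon)$.

On the other hand, $\Phi$, $\Phi_\epsilon$, $\Phi+\epsilon g$ and $\Phi_\epsilon+\epsilon g$ are psh weights on a fixed multiple of $D$, and they are locally bounded on $S$. Among such weights, a less singular one has at least as much non-pluripolar mass \cite[Theorem 1.16]{BEGZ}. Thus
\[
\int_S\WP^m\le(P_\epsilon+\epsilon D)^m,\qquad P_\epsilon^m\le\int_S(\WP+\epsilon\,dd^cg)^m=\int_S\WP^m+O(\epsilon).
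\]
So $\int_S\WP^m=P_\epsilon^m+O(\epsilon)$ as well. Letting $\epsilon\to0$ proves the theorem.
\end{proof}

\section{An application to the moduli of cscK manifolds}

Fix a Hilbert polynomial $P$. Let $\mathcal M_P$ be the moduli space of \cite{FS} of pairs $(Y,c_1(L))$, where $(Y,L)$ is a polarized cscK manifold with Hilbert polynomial $P$ and finite $\mathrm{Aut}(Y,L)$.

\begin{cor}
The sum of the Weil--Petersson volumes of the irreducible components of $\mathcal M_P$ is finite.
\end{cor}

\begin{proof}
By Matsusaka's big theorem, all polarized manifolds with Hilbert polynomial $P$ and finite automorphism group occur in one family over a scheme of finite type. Isomorphism of the pairs $(Y,c_1(L))$ is a constructible equivalence relation on its base, since the graphs of such isomorphisms have bounded degree. By generic slicing and Noetherian induction, there are finitely many smooth polarized families, over varieties $S_i$, in which every class occurs a finite and positive number of times.

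The cscK locus $U_i\subset S_i$ is Euclidean open. The holomorphic maps $U_i\to\mathcal M_P$ have finite fibers, and together they are surjective. Hence the $m$-dimensional part of the regular locus of $\mathcal M_P$ is covered, up to a set of measure zero, by those $U_i$ that have dimension $m$. Its volume is at most $\sum_{\dim S_i=m}\int_{U_i}\WP^m$, which is finite by Theorem \ref{thm-finite}.
\end{proof}

\end{document}
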